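\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\I}{\mathcal{I}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\keywords{K\"ahler--Ricci flow, isoperimetric profile, scalar curvature, K\"ahler hyperbolic manifolds}
\subjclass[2020]{53E30, 32Q20, 58J35}

\title[Isoperimetric comparison for K\"ahler--Ricci flow]{Isoperimetric comparison and curvature bounds for the K\"ahler--Ricci flow in every dimension}
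\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The scalar curvature of a K\"ahler--Ricci flow is bounded in terms of the dimension and one isoperimetric quantity of the initial metric, the least length of a loop enclosing a given symplectic area. An inequality of Euclidean type, with any positive constant, gives existence for all time and $|R|\le C/t$. If it holds only on balls of radius $r$, the same bound holds for a time comparable to $r^2$. A linear inequality gives $0\le R+n/t\le C/t^2$. It follows that on every complete K\"ahler manifold of bounded geometry whose K\"ahler form has a bounded primitive, the normalised flow converges to a K\"ahler--Einstein metric uniformly equivalent to the initial metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,g_0)$ be a connected, complete K\"ahler manifold of complex dimension $n$, with K\"ahler form $\omega_0$ and bounded curvature. The Ricci flow
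\begin{equation}\label{eq:RF}
\partial_t g=-2\Ric,\qquad g(0)=g_0
\end{equation}
has a unique maximal solution on an interval $[0,T)$ with curvature bounded on compact subintervals, and this solution is K\"ahler \cite{Shi,CZ}. These assumptions are in force throughout. We write $R$ for the Riemannian scalar curvature, and $C_n,c_n$ for positive constants depending only on $n$.

For $n=1$, Hamilton \cite{Ham95}, Andrews and Bryan \cite{AB} and Bryan \cite{Bry} showed that the isoperimetric profile controls the flow. In \cite{Bry}, a lower bound for the initial profile of the universal cover yields an upper bound for the curvature at all later times, and hence convergence. Bryan asks whether anything similar is true in higher dimensions, where the Gauss--Bonnet formula is no longer available to close the differential inequality for the profile.

We answer this for K\"ahler metrics in every dimension. The profile to use is that of loops. If $\omega_0=d\theta$, let $\I_\theta(a)$ be the infimum of the $g_0$-lengths of loops $\gamma$ with $|\oint_\gamma\theta|\ge a$.

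\begin{theorem}[Main Theorem]\label{thm:main}
Suppose that $\omega_0=d\theta$ and $\I_\theta\ge\phi$, where $\phi$ is a homeomorphism of $[0,\infty)$ whose inverse $\Phi$ satisfies $\log\Phi(L)=o(L^2)$ as $L\to\infty$. Then $T=\infty$, and for all $t>0$,
\begin{equation}\label{eq:main}
0\le R+\frac nt\le \frac{C_n}{t^3}\sum_{k=1}^\infty e^{-k^2}\,\Phi\big(C_nk\sqrt t\,\big)^2 .
\end{equation}
For the Euclidean and the linear profile, with any constants $\alpha,h>0$,
\begin{align}
\I_\theta(a)\ge\sqrt{4\pi\alpha a}\quad&\Longrightarrow\quad 0\le R+\frac nt\le\frac{C_n}{\alpha^2t},\label{eq:euclid}\\
\I_\theta(a)\ge ha\quad&\Longrightarrow\quad 0\le R+\frac nt\le\frac1{h^2t^2}.\label{eq:linear}
\end{align}
\end{theorem}

Neither the curvature nor the injectivity radius of $g_0$ enters these bounds. For a compact manifold they are applied on the universal cover. There is also a version for small loops, which applies to every compact K\"ahler manifold at some scale.

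\begin{theorem}\label{thm:small}
Let $\alpha\in(0,1]$ and $r_0>0$. Suppose that on every $g_0$-ball of radius $r_0$, the form $\omega_0$ has a primitive $\theta$ with $\I_\theta(a)\ge\sqrt{4\pi\alpha a}$. Then $T>c_n\alpha^2r_0^2$, and
\[
|R|\le \frac{C_n}{\alpha^2t}\qquad\text{for }0<t\le c_n\alpha^2r_0^2 .
\]
\end{theorem}

Perelman's pseudolocality theorem \cite{Per} bounds the whole curvature tensor, but needs a lower bound for the initial scalar curvature and an almost Euclidean isoperimetric constant. Here there is no such lower bound and the constant is arbitrary. Our hypotheses follow from bi-Lipschitz equivalence with a suitable \emph{Riemannian} metric, which need bear no relation to the complex structure (Example \ref{ex:bilip}). In this they differ from \cite{Sim}, where the bi-Lipschitz constant is close to $1$, and from \cite{CL}, where the reference metric is K\"ahler. For $n\ge2$ the restriction to scalar curvature is necessary, even when $\alpha=1$ (Example \ref{ex:quadric}).

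As an application, we extend Hamilton's convergence theorem for surfaces of higher genus \cite{Ham88} to all dimensions, without assuming a compact quotient.

\begin{theorem}\label{thm:convergence}
Suppose that $g_0$ has $|\Rm|\le\kappa$ and injectivity radius at least $\iota>0$, and that $\omega_0=d\theta$ with $\I_\theta(a)\ge ha$ for some $h>0$. Then $g(t)/2t$ converges to a complete K\"ahler metric $g_\infty$ with
\[
\Ric(g_\infty)=-g_\infty,\qquad C^{-1}g_0\le g_\infty\le Cg_0,\qquad C=C(n,\kappa,\iota,h).
\]
The convergence is uniform on $X$ in every $C^k$ norm of $g_\infty$, with error $O(t^{-\gamma})$ for every $\gamma<1$.
\end{theorem}

A linear isoperimetric inequality holds exactly when $\omega_0$ has a bounded primitive, which is Gromov's condition of K\"ahler hyperbolicity \cite{Gro}. When $X$ covers a compact manifold, the existence of $g_\infty$ is known from the ampleness of the canonical bundle \cite{CY}; see \cite{OAI} for compact Kobayashi hyperbolic manifolds. In the non-compact case, a uniformly equivalent K\"ahler--Einstein metric was obtained by Wu and Yau \cite{WY}, and through the flow by Tong \cite{Ton}, assuming negatively pinched holomorphic sectional curvature. Lott and Zhang \cite{LZ} proved convergence when the canonical bundle is already known to be uniformly positive. Theorem \ref{thm:convergence} assumes no sign for any curvature.

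The method is to follow the area form $\omega+2t\rho$, where $\rho$ is the Ricci form. It has a primitive $\theta(t)$ solving the Hodge heat equation, and $t^2R+nt+|\theta(t)|^2$ turns out to be a subsolution of the heat equation. Adding the squared gradient of a potential to $R$ is a classical device \cite{Ham88,SeT,SoT}, and the good behaviour of $1$-forms under the coupled heat flow was used by Ilmanen and Knopf \cite{IK}. Recently Jian and Song \cite{JS} have used a Bochner calculation and a Hodge heat evolution to bound the scalar curvature by a weighted integral near a finite time singularity. We shall also rely on Bamler's concentration estimates for the heat kernel \cite{Bam}.

Section \ref{sec:profile} converts the profile into bounds for primitives and collects the evolution equations. Section \ref{sec:comparison} proves the comparison theorem. The main difficulty there is to localise it without any control of the Ricci curvature or of collapsing. Section \ref{sec:models} treats the three model profiles, and section \ref{sec:convergence} proves Theorem \ref{thm:convergence}.

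\section{The Isoperimetric Profile}\label{sec:profile}

\subsection{Definition and Basic Properties}

Balls $B(z,r)$ and the distance $d_0$ always refer to $g_0$. In this subsection, so do lengths and norms. Loops are piecewise smooth and may intersect themselves.

\begin{defn}
Let $\theta$ be a smooth $1$-form on an open set $U\subset X$ with $d\theta=\omega_0$. Its \emph{isoperimetric profile} is
\[
\I_\theta(a)=\inf\Big\{L(\gamma):\gamma\text{ a loop in }U,\ \Big|\oint_\gamma\theta\Big|\ge a\Big\}.
\]
\end{defn}

Thus $\I_\theta\ge\phi$ means that $|\oint_\gamma\theta|\le\Phi(L(\gamma))$ for all loops in $U$, where $\Phi=\phi^{-1}$. If $U$ is simply connected, the profile does not depend on the primitive. If $X$ is a plane and $\phi$ is concave, the inequality $\I_\theta\ge\phi$ follows from the same inequality for the usual profile, by cutting a generic loop into simple ones.

\begin{example}\label{ex:bilip}
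Suppose that $A^{-2}\hat g\le g_0\le A^2\hat g$ for a Riemannian metric $\hat g$. By Wirtinger's inequality, $|\oint_\gamma\theta|$ is at most the area of any disc spanning $\gamma$. Take the $\hat g$-geodesic cone over $\gamma$ from one of its points.

If $(X,\hat g)$ is a Cartan--Hadamard manifold, this gives $|\oint_\gamma\theta|\le A^4L(\gamma)^2/4$, so \eqref{eq:euclid} applies. If moreover $\hat g$ has sectional curvature at most $-1$, it gives $|\oint_\gamma\theta|\le A^3L(\gamma)$, so \eqref{eq:linear} applies. If instead $\hat g$ has sectional curvature in $[-1,1]$ and injectivity radius at least $1$, the same construction in convex balls verifies the hypothesis of Theorem \ref{thm:small}, with $\alpha$ and $r_0$ depending only on $A$.
\end{example}

The next lemma is a case of the duality between isoperimetric inequalities and growth of primitives; compare \cite{Sik}.

\begin{lemma}\label{lem:primitive}
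Let $\theta$ be a primitive of $\omega_0$ on $B=B(z,r)$, where $0<r\le\infty$.
\begin{enumerate}
\item Let $p>0$ be continuous on $B$, with $\oint_\gamma\theta\le\oint_\gamma p\,ds$ for all loops in $B$. For every $\epsilon>0$ there is a smooth function $\beta$ with $|\theta+d\beta|\le(1+\epsilon)p$.
\item If $\I_\theta\ge\phi$, then for every $\delta>0$ there is a smooth primitive $\theta_0$ of $\omega_0$ on $B$ with
\[
|\theta_0|\le 4\,\Phi(6D)/D,\qquad D=d_0(z,\cdot)+\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\beta_0(y)$ be the infimum of $\int(p\,ds-\theta)$ over paths in $B$ from $z$ to $y$. Closing up these paths by one fixed path shows that $\beta_0(y)$ is finite. Along any path from $y$ to $y'$ we have $\beta_0(y')-\beta_0(y)\le\int(p\,ds-\theta)$. So $\beta_0$ is locally Lipschitz and $|\theta+d\beta_0|\le p$ almost everywhere. Mollify $\beta_0$ sufficiently finely in each chart of a locally finite cover, and sum with a partition of unity.

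(2) Run repeatedly around a loop $\gamma$, and cut the resulting path into consecutive arcs, the length $\ell_i$ of each being half the value of $D$ at its initial point. On the $i$th arc, $\ell_i\le D\le3\ell_i$. Join each division point to $z$ by a minimising geodesic, which lies in $B$. The $i$th triangle so formed has perimeter at most $6\ell_i$. The integral of $\theta$ around it is therefore at most $\Phi(6\ell_i)$, which is at most the integral of $p=3\Phi(6D)/D$ over the $i$th arc. Summing over $N$ turns gives $N\oint_\gamma\theta\le N\oint_\gamma p\,ds+O(1)$. Let $N\to\infty$ and apply (1).
\end{proof}

\subsection{Variational Formulae and Consequences}

From now on, norms and operators refer to $g(t)$, and $\Box=\partial_t-\Delta$. We normalise the trace and norm of $2$-forms by $\tr\omega=|\omega|^2=n$, so that $\tr\rho=R/2$ and $|\rho|^2=|\Ric|^2/2$. Put $d^cf=-df\circ J$. Then $dd^c=2i\partial\db$, $\tr dd^cf=\Delta f$ and $\dv d^cf=0$. Define
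\begin{gather*}
S=\omega+2t\rho,\qquad \sigma=\tr S=n+tR,\qquad P=t\sigma=t^2R+nt,\\
u=\tr\omega_0,\qquad w(x,t)=\int_0^t\sigma(x,s)\,ds .
\end{gather*}
All these functions are bounded on compact time intervals. By Shi's derivative estimates, so are $\nabla w$ and $\partial_t\sigma$. Every $1$-form $\xi$ satisfies
\begin{equation}\label{eq:norms}
|\xi|^2\le u\,|\xi|_{g_0}^2 .
\end{equation}

\begin{lemma}\label{lem:evolution}
We have
\begin{equation}\label{eq:evolution}
\Box P=|S|^2,\qquad S=\omega_0+dd^cw,\qquad \Box w=u .
\end{equation}
In particular $P,\sigma,w\ge0$. Suppose that on an open set, $d\theta_0=\omega_0$ and $\Box q=\dv\theta_0$, where $\theta_0$ is independent of time. Then on that set $\theta=\theta_0+d^cw+dq$ satisfies
\begin{equation}\label{eq:sub}
d\theta=S,\qquad \Box|\theta|^2=-2|\nabla\theta|^2,\qquad \Box\big(P+|\theta|^2\big)\le0 .
\end{equation}
\end{lemma}

\begin{proof}
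From $\Box R=2|\Ric|^2$ we get $\Box P=n+2tR+2t^2|\Ric|^2=|S|^2$, and $P\ge0$ by the maximum principle. Since $\partial_t\omega=-2\rho$ and $\partial_t\rho=\frac12dd^cR$, we have $\partial_tS=dd^c\sigma$. Integrating gives the second identity, and its trace is the third.

It follows that $d\theta=S$. As $S$ is closed and of type $(1,1)$, the K\"ahler identities give $-d^*S=d^c\sigma$. Hence
\[
-(d^*d+dd^*)\theta=d^c\sigma+d(\dv\theta_0+\Delta q)=\partial_t\theta .
\]
By the Weitzenb\"ock formula, $\partial_t\theta=\Delta\theta-\Ric(\theta)$. In the evolution of $|\theta|^2$ the Ricci term cancels against the variation of the metric, leaving $-2|\nabla\theta|^2$. Finally $|S|^2=|d\theta|^2\le2|\nabla\theta|^2$.
\end{proof}

Let $K(x,t;y,s)$ be the heat kernel of $\Box$, and let $\nu_{x,t;s}$ be the probability measure with density $K(x,t;\cdot,s)$ with respect to $g(s)$. For functions such that $f$ and $\Box f$ grow at most polynomially, Duhamel's formula reads
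\begin{equation}\label{eq:duhamel}
f(x,t)=\int f\,d\nu_{x,t;0}+\int_0^t\!\!\int\Box f\,d\nu_{x,t;s}\,ds .
\end{equation}
By the \emph{heat evolution} of $f_0$ we mean $(x,t)\mapsto\int f_0\,d\nu_{x,t;0}$. We use the following facts from \cite[Sections 2, 3 and 5]{Bam}. They hold for complete flows of bounded curvature by \cite[Appendix A]{Bam2}.

First, the heat evolution of a $1$-Lipschitz function stays $1$-Lipschitz. Second, with $H=(2n-1)\pi^2/2+4$, every $(x,t)$ has a \emph{centre} $z\in X$, for which
\begin{equation}\label{eq:centre}
\begin{gathered}
\int d_0(z,\cdot)^2\,d\nu_{x,t;0}\le Ht,\\
\nu_{x,t;0}\big(X\setminus B(z,r)\big)\le2\exp\Big(-\frac{(r-\sqrt{2Ht})_+^2}{8t}\Big).
\end{gathered}
\end{equation}
Third, $\int(|\nabla\log K|^2+R)\,d\nu_{x,t;s}\le n/(t-s)$, with the gradient taken in $y$. Since $R\ge-n/s$, this gives
\begin{equation}\label{eq:fisher}
\int|\nabla\log K|^2\,d\nu_{x,t;s}\le\frac n{t-s}+\frac ns .
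\end{equation}

The next estimate compares fixed subsets of $X$ with sublevel sets of solutions of the heat equation. It is a variant of an estimate of Bamler and Zhang \cite{BZ}.

\begin{lemma}\label{lem:speed}
The heat evolution $f$ of a $1$-Lipschitz function satisfies $|\partial_tf|\le\sqrt{\sigma/t}$.
\end{lemma}

\begin{proof}
Put $G=g+2t\Ric$, so that $|G|^2=2|S|^2$ and $\Box(t\Delta f)=\langle G,\nabla^2f\rangle$. For every real $\lambda$,
\[
\Box\big(2\lambda t\Delta f-\lambda^2P+|\nabla f|^2\big)=-\tfrac12\big|\lambda G-2\nabla^2f\big|^2\le0 .
\]
By the usual Bernstein estimate, $\sqrt t\,|\nabla^2f|$ is bounded on compact time intervals. So the function in parentheses is bounded, and it is at most $1+o(1)$ as $t\to0$. The maximum principle gives $2\lambda t\Delta f\le1+\lambda^2P$ for all $\lambda$, that is, $(t\Delta f)^2\le P$.
\end{proof}

We need three more standard facts. The parabolic Schwarz lemma (see \cite{SoT}) says that
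\begin{equation}\label{eq:schwarz}
\Box\log u\le\kappa' u,\qquad\kappa'=C_n\sup|\Rm(g_0)| .
\end{equation}
Next, each point is the centre of a \emph{uniform chart}: a local biholomorphism from the unit ball of $\CC^n$ under which $g_0$ is equivalent to the Euclidean metric, with a constant depending only on $n$ and the curvature bound. The charts may be taken injective if the constant may also depend on a positive lower bound for the injectivity radius. To see this, apply \cite[Proposition 1.2]{TY} to $g(t_0)$ for a small $t_0>0$. Finally, a K\"ahler--Ricci flow on a ball which is uniformly equivalent to the Euclidean metric satisfies interior estimates of all orders \cite{SW}.

The following lemma is due to Z.~Zhang \cite{Zha} for compact $X$, and the proof is his.

\begin{lemma}\label{lem:extend}
If $T<\infty$, then $\sigma$ is unbounded on $X\times[0,T)$.
\end{lemma}

\begin{proof}
Otherwise $R$ and $w$ are bounded on $X\times[0,T)$, and so the volume forms are uniformly equivalent. By \eqref{eq:evolution} and \eqref{eq:schwarz}, $\log u-\kappa'w$ is a subsolution, so $u\le ne^{\kappa'w}$ is bounded. Hence $g(t)$ is uniformly equivalent to $g_0$. The interior estimates in uniform charts bound the curvature up to time $T$, contradicting maximality.
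\end{proof}

\section{A comparison theorem}\label{sec:comparison}

\subsection{Comparison on a ball}

When the primitive is given only on a ball, \eqref{eq:sub} cannot be used until $\theta(t)$ is bounded near the boundary. A bound that depended on $u$ would involve the curvature of $g_0$. We shall see that the integral information in $\Box w=u$ is enough.

\begin{prop}\label{prop:local}
Let $0<t<T$ and $r>0$, and suppose that $\sigma\le r^2/t$ on $X\times[0,t]$. Let $\theta_0$ be a primitive of $\omega_0$ on $B=B(z,8r)$ with $|\theta_0|_{g_0}\le b$. Then there is a smooth function $q$ such that, at time $t$,
\[
P+|\theta_0+d^cw+dq|^2\le\int_B|\theta_0|_{g_0}^2\,d\nu_{x,t;0}+C_n(b^2+r^2)\,e^{-r^2/t}
\]
at every point $x$ with $\int d_0(z,\cdot)\,d\nu_{x,t;0}\le r$.
\end{prop}

\begin{proof}
By parabolic rescaling we may take $r=1$. Since $\sigma=n$ initially, $t\le1$. Also
\begin{equation}\label{eq:wbound}
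0\le w(\cdot,s)\le s/t\le1\qquad(0\le s\le t).
\end{equation}
In this proof $C$ depends only on $n$.

Let $f$ be the heat evolution of $d_0(z,\cdot)$. Integrating Lemma \ref{lem:speed} gives $|f-d_0(z,\cdot)|\le2$ on $X\times[0,t]$. So $\{f\le4\}$ is a compact subset of $B(z,7)\times[0,t]$. Let $\chi:X\to[0,1]$ be smooth, compactly supported in $B$ and equal to $1$ on $B(z,7)$. Put
\[
\xi=\chi\theta_0,\qquad q(y,s)=\int_0^s\!\!\int\dv\xi\,d\nu_{y,s;\tau}\,d\tau,\qquad\theta=\xi+d^cw+dq .
\]
Then $\Box q=\dv\xi$, and \eqref{eq:sub} holds on $B(z,7)\times[0,t]$.

\emph{Step 1: integral bounds.} Fix any $(x',t')$ with $0<t'\le t$. Write $\nu_s=\nu_{x',t';s}$, and write $\|\cdot\|_s$ for the $L^2(\nu_s)$ norm at time $s$. By \eqref{eq:norms}, \eqref{eq:evolution} and \eqref{eq:wbound},
\begin{equation}\label{eq:xi}
\int_0^s\|\xi\|_\tau^2\,d\tau\le b^2\int_0^s\!\!\int u\,d\nu_\tau\,d\tau=b^2\int w\,d\nu_s\le \frac{b^2s}t .
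\end{equation}
Applying \eqref{eq:duhamel} to $\Box w^2=2wu-2|\nabla w|^2$ gives
\begin{equation}\label{eq:dw}
\int_0^{t'}\|dw\|_s^2\,ds\le\int_0^{t'}\!\!\int wu\,d\nu_s\,ds\le1 .
\end{equation}
Next integrate by parts in the definition of $q$. The Cauchy--Schwarz inequality and \eqref{eq:fisher} give
\[
|q(y,s)|\le\sqrt n\int_0^s\Big(\int|\xi|^2d\nu_{y,s;\tau}\Big)^{1/2}\big((s-\tau)^{-1/2}+\tau^{-1/2}\big)\,d\tau .
\]
By Minkowski's inequality and the identity $\int\nu_{y,s;\tau}\,d\nu_s(y)=\nu_\tau$,
\[
\|q\|_s\le\sqrt n\int_0^s\|\xi\|_\tau(s-\tau)^{-1/2}d\tau+\sqrt n\int_0^s\|\xi\|_\tau\,\tau^{-1/2}d\tau .
\]
The first integral is a convolution with a function in $L^{4/3}(0,1)$. By Young's inequality and \eqref{eq:xi}, it has norm at most $Cb$ in $L^4(0,t')$. In the second integral, \eqref{eq:xi} shows that the interval $[2^{-k-1}s,2^{-k}s]$ contributes at most $2^{-k/2}b$. Therefore
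\begin{equation}\label{eq:q}
\Big(\int_0^{t'}\|q\|_s^4\,ds\Big)^{1/4}\le Cb .
\end{equation}

\emph{Step 2: a pointwise bound for $\theta$.} Let $\eta$ be a fixed smooth function of $f$, with values in $[0,1]$, equal to $1$ where $f\le3$ and to $0$ where $f\ge4$. Since $\Box f=0$ and $|\nabla f|\le1$, we have $|\nabla\eta|+|\Box\eta|\le C$. The function $\eta^3|\theta|$ is continuous and compactly supported on $X\times[0,t]$. Let $M$ be its maximum, attained at $(x',t')$. We claim that
\begin{equation}\label{eq:M}
M\le C(b+1).
\end{equation}
This is clear if $t'=0$. Otherwise we use the notation of Step 1. By \eqref{eq:sub},
\[
\Box\big(\eta^6|\theta|^2\big)\le-\eta^6|\nabla\theta|^2+C\eta^4|\theta|^2 .
\]
Putting $E^2=\int_0^{t'}\|\eta^3\nabla\theta\|_s^2\,ds$, we deduce from \eqref{eq:duhamel} that
\begin{equation}\label{eq:ME}
M^2+E^2\le b^2+C\int_0^{t'}\!\!\int\eta^4|\theta|^2\,d\nu_s\,ds .
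\end{equation}
In the last integral, replace one factor $\theta$ by $\xi+d^cw+dq$, and move the derivative off $q$:
\begin{align*}
\int\eta^4|\theta|^2d\nu_s
&=\int\eta^4\langle\theta,\xi+d^cw\rangle\,d\nu_s\\
&\quad-\int q\big(\eta^4\dv\theta+4\eta^3\langle d\eta,\theta\rangle+\eta^4\langle d\log K,\theta\rangle\big)\,d\nu_s\\
&\le M\big(\|\xi\|_s+\|dw\|_s\big)+C\|q\|_s\big(\|\eta^3\nabla\theta\|_s+M+M\|\nabla\log K\|_s\big).
\end{align*}
By \eqref{eq:fisher}, the function $\|\nabla\log K\|_s$ has norm at most $C$ in $L^{4/3}(0,t')$. So \eqref{eq:xi}, \eqref{eq:dw}, \eqref{eq:q} and H\"older's inequality turn \eqref{eq:ME} into
\[
M^2+E^2\le b^2+C(b+1)(M+E).
\]
This proves \eqref{eq:M}.

\emph{Step 3: a barrier.} On $\{f\le3\}$ the function $Q=P+|\theta|^2$ is a subsolution. Since $P\le1$, it is at most $Q_1=C(b^2+1)$ there, by \eqref{eq:M}. Let $F$ be the heat evolution of $|\xi|_{g_0}^2$. For $\lambda>0$ the function
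\[
F(y,s)+Q_1\exp\big(\lambda(f(y,s)-3)+\lambda^2s\big)
\]
is a supersolution, because $|\nabla f|\le1$. It is at least $Q$ when $s=0$ and when $f=3$, and hence on the whole compact set $\{f\le3\}$. Taking $s=t$ and $\lambda=1/t$, we obtain $Q\le F+Q_1e^{-1/t}$ wherever $f\le1$.
\end{proof}

\subsection{Comparison on the whole manifold}

\begin{theorem}\label{thm:comparison}
Let $\theta_0$ be a primitive of $\omega_0$ on $X$ such that, for some $z\in X$, $\sup_{B(z,r)}|\theta_0|_{g_0}\le e^{o(r^2)}$ as $r\to\infty$. Let $F$ be the heat evolution of $|\theta_0|_{g_0}^2$. Then
\begin{equation}\label{eq:comparison}
t^2R+nt\le F\qquad\text{on }X\times[0,T).
\end{equation}
Moreover, the primitive $\theta_0+d^cw$ of $\omega+2t\rho$ satisfies, for every loop $\gamma$,
\begin{equation}\label{eq:loops}
\Big|\oint_\gamma(\theta_0+d^cw)\Big|\le\oint_\gamma\big(F-t^2R-nt\big)^{1/2}\,ds_{g(t)} .
\end{equation}
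\end{theorem}

\begin{proof}
Fix $t\in(0,T)$ and a compact subset of $X$. For large $r$, Proposition \ref{prop:local} applies at every point of this set, and its error term tends to zero as $r\to\infty$. This gives \eqref{eq:comparison}. It also gives \eqref{eq:loops}, since $dq$ has integral zero around $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is $P\ge0$. Given $(x,t)$, let $z$ be a centre. Lemma \ref{lem:primitive}(2) with $\delta=\sqrt t$ gives a primitive with
\[
|\theta_0|_{g_0}^2\le\frac{16}t\,\Phi(6D)^2,\qquad D=d_0(z,\cdot)+\sqrt t .
\]
It has the growth required in Theorem \ref{thm:comparison}. By \eqref{eq:centre}, if $C_n$ is large, the set where $C_n(k-1)\sqrt t<6D\le C_nk\sqrt t$ has $\nu_{x,t;0}$-measure at most $3e^{-k^2}$ for each $k\ge1$. Summing over $k$ in \eqref{eq:comparison} proves \eqref{eq:main} for $t<T$. The right hand side of \eqref{eq:main} is locally bounded on $(0,\infty)$, so $T=\infty$ by Lemma \ref{lem:extend}.

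For \eqref{eq:euclid}, take $\Phi(L)=L^2/4\pi\alpha$. For \eqref{eq:linear}, Lemma \ref{lem:primitive}(1) gives primitives with $|\theta_0|_{g_0}\le(1+\epsilon)/h$. Apply \eqref{eq:comparison} and let $\epsilon\to0$.
\end{proof}

\section{Model solutions}\label{sec:models}

The three cases below correspond to surfaces of genus $0$, genus $1$ and higher genus.

\subsection{Small loops}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Put $r=r_0/8$. Suppose that $0<t<T$ satisfies
\begin{equation}\label{eq:bootstrap}
Ht\le r^2\qquad\text{and}\qquad\sigma\le r^2/t\ \text{ on }X\times[0,t].
\end{equation}
Given $x$, let $z$ be a centre of $(x,t)$. By Lemma \ref{lem:primitive}(2), there is a primitive on $B(z,8r)$ with
\[
|\theta_0|_{g_0}\le\frac{12}\alpha\big(d_0(z,\cdot)+\sqrt t\,\big)\le\frac{108\,r}\alpha .
\]
By \eqref{eq:centre}, Proposition \ref{prop:local} applies at $x$. Since $r^2e^{-r^2/t}\le t$, it gives
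\begin{equation}\label{eq:improved}
\sigma(x,t)\le C_1\alpha^{-2},
\end{equation}
where $C_1$ depends only on $n$. We may assume that $C_1\ge H>n$.

Let $t_*=\alpha^2r^2/2C_1$ and $m(t)=\sup_{X\times[0,t]}\sigma$. The function $m$ is continuous on $[0,T)$, and $m(0)=n$. If $t\le t_*$ and $m(t)\le2C_1\alpha^{-2}$, then \eqref{eq:bootstrap} holds at all positive times up to $t$, so $m(t)\le C_1\alpha^{-2}$ by \eqref{eq:improved}. By continuity, $m\le C_1\alpha^{-2}$ on $[0,t_*]\cap[0,T)$. Lemma \ref{lem:extend} now gives $T>t_*$.
\end{proof}

In particular, the isoperimetric profile bounds the first Chern class from above.

\begin{cor}
If $X$ is compact and satisfies the hypothesis of Theorem \ref{thm:small}, then $[\omega_0]-4\pi c_n\alpha^2r_0^2\,c_1(X)$ is a K\"ahler class.
\end{cor}

\begin{proof}
It is the class of $\omega(t)$ at $t=c_n\alpha^2r_0^2$.
\end{proof}

\subsection{The Euclidean profile}

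On $\CC^n$, equality holds in \eqref{eq:comparison} at $x$ for the primitive $\frac14d^c|y-x|^2$. Complex submanifolds of Euclidean space inherit the inequality $\I_\theta(a)\ge\sqrt{4\pi a}$, and for them the comparison gives a sharp bound.

\begin{prop}\label{prop:submanifold}
Let $X\subset\CC^N$ be a closed complex submanifold whose induced metric $g_0$ has bounded curvature. Then $T=\infty$ and $R\le0$ for all $t$.
\end{prop}

\begin{proof}
Fix $x\in X$ and put $\psi(y)=|y-x|^2/4$. Then $\theta_0=d^c\psi$ is a primitive of $\omega_0$ with $|\theta_0|_{g_0}^2\le\psi$. Since $\Box\psi=-u$, the heat evolution of $\psi$ is $\psi+w$. At the point $x$, \eqref{eq:comparison} therefore gives $t\,\partial_tw\le w$. So $w(x,t)/t$ is non-increasing, with initial value $n$, and $\sigma=\partial_tw\le w/t\le n$. Thus $R\le0$, and $T=\infty$ by Lemma \ref{lem:extend}.
\end{proof}

\begin{example}\label{ex:quadric}
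For $n\ge2$, the scalar curvature in \eqref{eq:euclid} cannot be replaced by the full curvature. Let $X=\{\sum y_j^2=1\}\subset\CC^{n+1}$. Then $\omega_0^n$ is a constant multiple of $|y|^2\,\Omega\wedge\bar\Omega$, where $\Omega$ is the holomorphic residue form. Hence $\log|y|^2+\log(\omega^n/\omega_0^n)$ is the heat evolution of $\log|y|^2$. At a point $x$ of the real sphere $S^n\subset X$, Jensen's inequality and the last proof give
\[
\frac{\omega^n}{\omega_0^n}(x,t)\le\int|y|^2\,d\nu_{x,t;0}=1+4w(x,t)\le1+4nt .
\]
The flow is invariant under $O(n+1)$ and under complex conjugation. So $S^n$ is totally geodesic, and $g(t)=a(t)^2g_0$ on $TX$ along $S^n$. The sectional curvature along $S^n$ is then $a^{-2}\ge(1+4nt)^{-1/n}$, and $t\sup|\Rm|\to\infty$.
\end{example}

\subsection{The linear profile}

If $\I_\theta(a)\ge ha$, then \eqref{eq:loops} shows that the same inequality persists for all time, with area measured by $\omega+2t\rho$ and length by $g(t)$.

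The model is complex hyperbolic space, with holomorphic sectional curvature $-4$. If $\beta$ is a Busemann function, then $\frac12d^c\beta$ is a primitive of norm $\frac12$, so we may take $h=2$. The flow is $g(t)=(1+4(n+1)t)g_0$, and
\[
t^2R+nt=\frac{nt}{1+4(n+1)t}\longrightarrow\frac n{n+1}\cdot\frac1{h^2}.
\]
Thus the constant $1$ in \eqref{eq:linear} is the best one that is independent of the dimension.

\section{Convergence}\label{sec:convergence}

We now assume the hypotheses of Theorem \ref{thm:convergence}, and constants may depend on $n,\kappa,\iota,h$. By Lemma \ref{lem:primitive}(1) we may take $|\theta|_{g_0}\le b=2/h$.

The estimate \eqref{eq:linear} controls the volume form. To control the metric when $n\ge2$, we also need a barrier at each point. Following Gromov \cite{Gro}, consider the operators
\[
\db_\lambda=\db-i\lambda\,\theta^{0,1}\wedge .
\]
They satisfy $\db_\lambda^2=0$, since $\db\theta^{0,1}=0$. On the half ball in an injective uniform chart we can write $\theta^{0,1}=\db\beta$ with $|\beta|\le C$, and then $\omega_0=dd^c\operatorname{Im}\beta$. An $(n,0)$-form $\Omega$ satisfies $\db_\lambda\Omega=0$ there exactly when $e^{-i\lambda\beta}\Omega$ is holomorphic. For real $\lambda$, it follows that
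\begin{equation}\label{eq:lelong}
dd^c\log|\Omega|_{g_0}^2=2\rho_0-2\lambda\omega_0\qquad\text{where }\Omega\ne0,
\end{equation}
with $\rho_0$ the Ricci form of $g_0$. Such forms are plentiful for large $\lambda$. We continue them analytically to negative $\lambda$, keeping a lower bound at a chosen point.

\begin{lemma}\label{lem:sections}
There are $\epsilon,c,C>0$ with the following property. For every $x\in X$ there are $\lambda\le-\epsilon$ and an $(n,0)$-form $\Omega$ on $X$ such that
\[
\db_\lambda\Omega=0,\qquad|\Omega|_{g_0}(x)\ge c,\qquad\sup_X|\Omega|_{g_0}\le C .
\]
\end{lemma}

\begin{proof}
All norms here refer to $g_0$, and $\|\cdot\|$ is the $L^2$ norm. By the local description above and the mean value inequality,
\begin{equation}\label{eq:mean}
\sup|\Omega|\le C\|\Omega\|\qquad\text{if }\db_\lambda\Omega=0,
\end{equation}
uniformly for $\lambda$ in a bounded subset of $\CC$.

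We first claim that there are $\lambda_1,\delta>0$ such that
\begin{equation}\label{eq:gap}
\|\db_\lambda\zeta\|^2+\|\db_\lambda^*\zeta\|^2\ge\delta^2\|\zeta\|^2
\end{equation}
for all real $\lambda\ge-\lambda_1$ and all compactly supported $(n,1)$-forms $\zeta$. Gromov's theorem \cite[1.4.A]{Gro} states that on a complete K\"ahler manifold with $\omega_0=d\theta$ and $|\theta|\le b$, the Hodge Laplacian on $L^2$ forms of degree other than $n$ is at least $c_nb^{-2}$. This gives \eqref{eq:gap} for $\lambda=0$. As $\db_\lambda-\db$ has norm at most $|\lambda|b$, the estimate persists for $|\lambda|\le\lambda_1$. For $\lambda\ge\lambda_1$ it follows from the Bochner--Kodaira--Nakano inequality, since $\db_\lambda$ defines a line bundle of curvature $\lambda\omega_0$.

Since $g_0$ is complete, \eqref{eq:gap} implies that every $\db_\lambda$-closed $(n,1)$-form $\zeta$ in $L^2$ equals $\db_\lambda\Omega$ for some $\Omega$ with $\|\Omega\|\le\|\zeta\|/\delta$ \cite[Chapter VIII]{Dem}.

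Next, for a large constant $\lambda_0$ there is a form with
\[
\db_{\lambda_0}\Omega=0,\qquad\|\Omega\|=1,\qquad|\Omega|(x)\ge c .
\]
Indeed, let $y$ be a uniform chart at $x$, and let $\chi$ be a fixed cut-off supported in the half ball and equal to $1$ near $0$. The weight $2n\chi\log|y|$ has complex Hessian at least $-C\omega_0$. For $\lambda_0=C+1$, H\"ormander's estimate with this weight corrects $\chi e^{i\lambda_0\beta}dy^1\wedge\dots\wedge dy^n$ to a solution, by a term of bounded norm that vanishes at $x$.

Put $\epsilon=\min(\lambda_1,\delta/4b)$. Suppose that $-\epsilon<\lambda\le\lambda_0$, and that $\db_\lambda\Omega_0=0$, $\|\Omega_0\|=1$ and $|\Omega_0|(x)\ge c$. Solve inductively
\[
\db_\lambda\Omega_k=i\theta^{0,1}\wedge\Omega_{k-1},\qquad\|\Omega_k\|\le(b/\delta)^k .
\]
This is possible because $\db_\lambda(\theta^{0,1}\wedge\Omega_{k-1})=-\theta^{0,1}\wedge\db_\lambda\Omega_{k-1}=0$. For complex $\mu$ with $|\mu|<2\epsilon$, the sum $\Omega(\mu)=\sum\mu^k\Omega_k$ has norm at most $2$ and satisfies $\db_{\lambda+\mu}\Omega(\mu)=0$.

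Near $x$, the forms $e^{-i(\lambda+\mu)\beta}\Omega(\mu)$ are holomorphic and depend holomorphically on $\mu$ in $L^2$. So $\mu\mapsto\Omega(\mu)(x)$ is holomorphic. It is bounded by \eqref{eq:mean}, and it has size at least $c$ at $\mu=0$. By Montel's theorem and the identity theorem, every such function has size at least $c'$ at some $\mu\in[-\epsilon,-\epsilon/2]$, where $c'>0$ depends only on these bounds.

Normalising this $\Omega(\mu)$, we have lowered $\lambda$ by at least $\epsilon/2$ and kept a uniform lower bound at $x$. After at most $2\lambda_0/\epsilon+3$ steps we reach $\lambda\in(-2\epsilon,-\epsilon]$. The upper bound for $|\Omega|$ is \eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
By Theorem \ref{thm:main}, $T=\infty$. Choose $t_0=t_0(n,\kappa)>0$ such that $\frac12g_0\le g(t)\le2g_0$ on $[0,t_0]$. Put
\[
\tilde\omega=\frac{\omega}{2t},\qquad v=\log\frac{\tilde\omega^n}{\omega_0^n},\qquad\psi=\frac1t\int_0^tv\,ds .
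\]
Integrating $\partial_t\omega=-2\rho_0+dd^cv$ gives
\begin{equation}\label{eq:potential}
\tilde\omega=\frac{\omega_0}{2t}-\rho_0+\frac12dd^c\psi .
\end{equation}
By \eqref{eq:linear}, $|\partial_tv|=R+n/t\le(ht)^{-2}$. Hence $v$, $\psi$ and $t\partial_t\psi=v-\psi$ are bounded for $t\ge t_0$. Moreover $v$ has a uniform limit $v_\infty$, and
\begin{equation}\label{eq:rate}
\sup|\psi-v_\infty|=O(t^{-1}\log t).
\end{equation}

Fix $x$, and take $\Omega$ and $\lambda$ from Lemma \ref{lem:sections}. We use $\Omega$ as a singular barrier, in the manner of Tsuji \cite{Tsu}. Away from the zeros of $\Omega$, put $\Psi=\psi-\log|\Omega|_{g_0}^2$. For $t\ge t_0$ we have $\Psi\ge-C$. By \eqref{eq:lelong} and \eqref{eq:potential},
\[
\Delta\Psi=\frac nt+\Big(2\lambda-\frac1t\Big)u,\qquad\text{so}\qquad\Box\Psi\ge2\epsilon u-\frac Ct .
\]
Let $A=(\kappa'+1)/2\epsilon$ and $Z=\log(tu)-A\Psi$. Then $e^Z\le Ctu$, and \eqref{eq:schwarz} gives
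\[
\Box Z\le\frac Ct-u\le\frac{C-ce^Z}t .
\]
The function $Z$ is bounded above on compact time intervals, is at most $C$ at time $t_0$, and tends to $-\infty$ at the zeros of $\Omega$. By the maximum principle, $Z\le C$ for all $t\ge t_0$. Since $\Psi(x,t)\le C$, we conclude that $tu(x,t)\le C$.

As $x$ was arbitrary, $\tilde\omega\ge C^{-1}\omega_0$ for $t\ge t_0$. The bound for $v$ then gives $\tilde\omega\le C\omega_0$. Apply the interior estimates to the flow on $[t/2,t]$, rescaled by $1/t$. They bound all derivatives of $\tilde\omega(t)$ on the half balls of the uniform charts, independently of the chart and of $t\ge2t_0$.

For $t'>t$, equations \eqref{eq:potential} and \eqref{eq:rate} write $\tilde\omega(t')-\tilde\omega(t)$ as a form of size $O(t^{-1})$ plus $dd^c$ of a function of size $O(t^{-1}\log t)$. Interpolating with the derivative bounds, the difference is $O(t^{-\gamma})$ in every $C^k$, for every $\gamma<1$. The limit $\omega_\infty$ is uniformly equivalent to $\omega_0$. It satisfies $\omega_\infty^n=e^{v_\infty}\omega_0^n$ and $\omega_\infty=-\rho_0+\frac12dd^cv_\infty$, so its Ricci form is $-\omega_\infty$.
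\end{proof}

\begin{remark}
Any metric on a closed orientable surface of higher genus is bi-Lipschitz to a hyperbolic metric made by gluing a polygon. By Example \ref{ex:bilip}, the estimate \eqref{eq:linear} and Theorem \ref{thm:convergence} apply to its universal cover. The isoperimetric proof of convergence in this case therefore does not need the uniformisation theorem, as was hoped in \cite{Bry}.
\end{remark}

\begin{remark}
Two questions are left open. The dependence on $\alpha$ in \eqref{eq:euclid} is not optimal when $n=1$, where the models of \cite{Bry} give a bound of order $1/\alpha t$, and we do not know the best constant for $n\ge2$. Also, Theorem \ref{thm:small} assumes the isoperimetric inequality on every ball of radius $r_0$. We do not know whether the inequality on a single ball bounds the scalar curvature at its centre.
\end{remark}

\end{document}
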